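\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}

\title{Traveling waves for the Navier--Stokes equations near the incompressible limit:\\ stability under perturbations of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the viscous shock profiles of the one-dimensional isentropic Navier--Stokes equations with constant viscosity and pressure $p=\rho^\gamma$. For large $\gamma$ these profiles are congestion fronts: they join an almost incompressible phase to an almost pressureless one through a thin layer. We prove that, for every compression ratio and every sufficiently large $\gamma$, the front is globally asymptotically stable. It attracts, uniformly in space and up to a shift, every solution issued from an $H^1$ perturbation without vacuum that decays exponentially ahead of the front. Neither the shock nor the perturbation is small, and the threshold on $\gamma$ does not depend on the size of the perturbation. We also obtain a relaxation estimate that is uniform as $\gamma\to\infty$. The proof glues the physical entropy, behind the front, to a translation invariant energy, ahead of it, at a depth that adapts to the dissipation.

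\medskip
\noindent{\bf Keywords:} compressible Navier--Stokes equations, traveling waves, viscous shocks, incompressible limit, congestion, large data, stability.

\noindent{\bf MSC:} 35C07, 35B35, 35B40, 35Q30, 76N10.
\end{abstract}

\section{Introduction}

We are interested in the long-time behavior of fronts in a viscous medium with a stiff pressure. In Lagrangian mass coordinates, the specific volume $v=1/\rho$ and the velocity $u$ solve
\begin{equation}\label{NS}
v_t-u_x=0,\qquad u_t+p(v)_x=\Big(\frac{u_x}{v}\Big)_x,\qquad p(v)=v^{-\gamma}.
\end{equation}
We write $U=(v,u)$ and prescribe end states $U_\pm=(v_\pm,u_\pm)$ such that
\begin{equation}\label{RH}
v_-=1<v_+,\qquad u_--u_+=s(v_+-1),\qquad s=\Big(\frac{1-p_+}{v_+-1}\Big)^{1/2},\qquad p_+=v_+^{-\gamma}.
\end{equation}
System \eqref{NS} then has a traveling wave $\bar U(x-st)$ joining $U_-$ to $U_+$, which is unique up to translation. After a scaling and a reflection, every shock of a $\gamma$-law gas with constant viscosity has this form, $v_+$ being its compression ratio.

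When $\gamma\to\infty$, the pressure law turns into the constraints $v\ge1$, $p\ge0$, $(v-1)p=0$. This \emph{incompressible limit} was studied by Lions and Masmoudi \cite{LM} for fluids, and in \cite{PQV,VZ} for models of living tissues. The limit of $\bar U$ is a congested block, where $v=1$, which advances into a free zone without pressure. For finite $\gamma$ the two phases are joined by a layer of width $O(1/\gamma)$, in which the pressure varies by an amount of order one.

\medskip
Does this layer destabilize the front? The question was raised by Dalibard, Lopez-Ruiz and Perrin \cite{DLP} for a scalar model with the same pressure law, in which the momentum equation is replaced by Darcy's law and a growth term drives the front. They obtain stability for perturbations that are exponentially small in $\gamma$. For the Navier--Stokes equations, which have no comparison principle, Dalibard and Perrin \cite{DP1} use a singular pressure law, and the size of the admissible perturbations again vanishes in the limit. In \cite{DP2} they treat the limit system, for small perturbations of the free zone.

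The same restriction runs through the theory of viscous shocks. For scalar conservation laws, every profile is stable under large perturbations \cite{FS}. For \eqref{NS}, Matsumura and Nishihara \cite{MN} treated small perturbations, under a condition on the amplitude of the shock which becomes more restrictive as $\gamma$ grows. Shocks of large amplitude were studied by spectral methods in \cite{MZ,HLZ} and by energy methods in \cite{MW,VY,HH}, always for small perturbations. Large perturbations have been reached for weak shocks: see \cite{WZZ} for large oscillations of the density, and the contraction theorem of Kang and Vasseur \cite{KV} for density-dependent viscosities. We know of no earlier stability result for \eqref{NS} in which both the shock and the perturbation are large.

In this paper we prove such a result for all sufficiently stiff pressures.

\subsection*{Statement of main results}

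We consider continuous initial data $U_0=(v_0,u_0)$ which satisfy, for some $\kappa_0>0$,
\begin{equation}\label{data}
\inf v_0>0,\qquad U_0-U_-\in H^1(\R_-),\qquad e^{\kappa_0x}(U_0-U_+)\in H^1(\R_+).
\end{equation}
System \eqref{NS} then has a unique global strong solution \cite{Ka,KS,MV}. On bounded time intervals, $v$ and $1/v$ are bounded, $U-\bar U\in C_tH^1_x$ and $u_x\in L^2_tH^1_x$.

\begin{thm}\label{thm1}
Let $v_+>1$ and $\kappa_0>0$. There exists $\gamma_0=\gamma_0(v_+,\kappa_0)$ with the following property. If $\gamma\ge\gamma_0$, then for every initial datum satisfying \eqref{data} there is a shift $Y(t)=st+o(t)$ such that
\[
\sup_{x\in\R}\big|U(t,x)-\bar U(x-Y(t))\big|\longrightarrow0\qquad\text{as }t\to+\infty .
\]
\end{thm}

The datum may contain gaps in the congested block, congested clusters in the free zone, and arbitrarily large velocities. No condition is imposed on its mass or momentum.

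Our second result shows that the relaxation does not slow down in the incompressible limit. The entropy relative to the congested state is
\[
\Phi(U)=\frac{(u-u_-)^2}{2}+Q(v),\qquad Q(v)=\int_1^v(1-p(v'))\,dv'\ge0 .
\]

\begin{thm}\label{thm2}
Let $v_+>1$. There exist $\gamma_0$ and $C$, depending only on $v_+$, such that the following holds for $\gamma\ge\gamma_0$. Let $U_0-\bar U\in H^1(\R)$ with $\inf v_0>0$. Assume that on some half-line $[X_0,\infty)$, $U_0$ coincides either with $U_+$, or with a translate of $\bar U$ such that $v_0(X_0)\ge(1+v_+)/2$. Set $E_0=\int_{-\infty}^{X_0}\Phi(U_0)$. Then there is an increasing function $X$, with $X(0)=X_0$, such that
\begin{multline*}
\sup_{t\ge0}\int_{-\infty}^{X(t)}\Phi(U(t))\,dx
+\int_0^\infty\inf_{Y\in\R}\|U(t)-\bar U(\cdot-Y)\|^2_{H^1(X(t),\infty)}\,dt\\
+\int_0^\infty\big(v(t,X(t))-1-\gamma^{-9/10}\big)_+\,dt\le C(1+E_0).
\end{multline*}
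\end{thm}

The last term expresses that $X(t)$ follows the edge of the congested zone. In particular, the total time during which the flow ahead of $X(t)$ is at distance more than $\delta$ from the fronts is at most $C(1+E_0)\delta^{-2}$, whatever the value of $\gamma$.

\begin{rmk}
The proof needs $\gamma$ to be large, and says nothing about strong shocks for, say, $\gamma\le3$. We do not prove that $Y(t)-st$ converges. We treat neither the singular pressure of \cite{DP1} nor growth terms.
\end{rmk}

Let us describe the proof. We use two unknowns, $n$ and $g$, which vanish on all translates of the front and solve a linear system. Ahead of the front, $\int n^2$ is dissipated regardless of the size of the solution. Behind it, where strong acoustic waves may be present, we use only $\int\Phi$. If the two functionals are glued at the edge of the free zone, the boundary terms have a good sign for all states, and we get a Lyapunov inequality up to an error $O(\gamma^{-1}\ln\gamma)$ per unit time. When the dissipation is much larger than this error, nothing more is needed. When it is not, we show that the layer has the shape of the front. We can then move the gluing point behind the layer, deep enough for the remaining error to be absorbed by the dissipation.

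Several ingredients are classical. The effective velocity goes back to Shelukhin \cite{Sh} and to Bresch and Desjardins \cite{BD}. The system for $(n,g)$ has the form of the linearized integrated system of \cite{MN}, written in the variables of \cite{MW,VY}. Gluing entropies along a curve that depends on the solution is the idea of the relative entropy method with shifts \cite{LV,KV}. The potential used in Lemma \ref{lem:free} comes from \cite{KS}, and the bounds on $v$ in Section \ref{sec:long} follow \cite{Ka}.

\medskip
Section \ref{sec:TW} describes the traveling waves and the free zone. The two theorems are proved in Section \ref{sec:stab}. The proofs of the technical lemmas are gathered in Section \ref{sec:tech}.

\section{Traveling waves and the free zone}\label{sec:TW}

Except in Section \ref{sec:long}, the constants $c,C>0$ and those implied by $\lesssim$ and $O(\cdot)$ depend only on $v_+$ and $\kappa_0$. The symbol $o(\cdot)$ refers to the limit $\gamma\to\infty$ and is uniform in the data. We always take $\gamma$ large, so that $c\le s\le C$, and we set
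\[
c_0=\frac s4,\quad \kappa=\min\Big(\frac{\kappa_0}2,\frac s{32}\Big),\quad
\e=\frac{10\ln\gamma}{\gamma},\quad\lambda=\gamma^{-0.99},\quad\tau=\gamma^{-0.98},\quad\alpha=\frac1\lambda .
\]
Thus $1/\gamma\ll\e\ll\lambda\ll\tau$, and $p(v)\le\gamma^{-4}$ when $v\ge1+\e/2$.

\subsection{Unknowns that vanish on the front}

Let
\[
\theta=v-1,\qquad y=\ln v,\qquad w=u-u_-,\qquad q=p-1,\qquad\eta=w-y_x,
\]
and
\[
n=w+s\theta,\qquad g=q-s\eta,\qquad R=q+s^2\theta,\qquad\sigma=\frac{n_x}v-g=\frac{w_x}v-q+sw .
\]
A subscript $+$ on $\theta$, $y$ or $\eta$ denotes the value at $U_+$. By \eqref{RH}, $n$, $g$ and $R$ vanish at both end states. Since $y_t=w_x/v$ and $\eta_t=-q_x=\gamma p\,y_x$, a direct computation gives
\begin{gather}
n_t=\sigma_x,\qquad g_t=-\frac{\gamma p}{v}\,n_x=-\gamma p(\sigma+g),\qquad\eta_t=\gamma p(w-\eta),\label{ng}\\
y_x=n+\frac{g-R}s,\qquad y_t=R+\sigma-sn,\label{yy}\\
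\p_t\Phi=\p_x\Big(w\Big(\frac{w_x}v-q\Big)\Big)-\frac{w_x^2}v,\qquad
\p_t\Big(\frac{\eta^2}2+Q\Big)=-\p_x(qw)-\gamma p\,y_x^2 .\label{ent}
\end{gather}
As a function of $v$, $R$ is strictly convex, negative on $(1,v_+)$ and positive outside $[1,v_+]$. The front is characterized by $n=g=0$, so its profile solves $\bar y'=-R/s$ and is increasing. We note that
\begin{equation}\label{Rprime}
\frac s2\le\frac1s\,\frac{dR}{dy}=sv-\frac{\gamma p}s\le sv\qquad\text{when }\theta\ge\e/2 .
\end{equation}

The usual energy estimates with truncated weights show that, on bounded time intervals, $e^{\kappa_0x}(v-v_+)\in L^\infty_tH^1(\R_+)$ and $e^{\kappa_0x}(u-u_+)\in L^\infty_tL^2(\R_+)\cap L^2_tH^1(\R_+)$. Since $\eta$ solves an ordinary differential equation in time, $\eta$ and $g$ have $L^2$ traces on the lines $x=x_0+c_0t$. This justifies the computations below.

\subsection{The edge of the free zone}

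We choose $X_0$ such that, for $x\ge X_0$,
\begin{equation}\label{H}
|y(0,x)-y_+|\le\ln\Big(\frac{2v_+}{1+v_+}\Big)e^{-\kappa(x-X_0)},\qquad
\Big|\int_x^\infty(\eta(0,\cdot)-\eta_+)\Big|\le\gamma^{-2}e^{-\kappa(x-X_0)} .
\end{equation}
By \eqref{data}, any large $X_0$ will do. In the setting of Theorem \ref{thm2}, \eqref{Rprime} shows that \eqref{data} and \eqref{H} hold with the given $X_0$ and with $\kappa_0$ depending only on $v_+$. Note that \eqref{H} implies $\theta_+/2\le\theta(0,x)\le2\theta_+\le2/s^2$ for $x\ge X_0$.

Let $\nu\in(0,1)$ be a small constant, which is fixed in Section \ref{sec:large}.

\begin{df}
The right-continuous curve $X$ starts from $X_0$ and moves with speed $c_0$ as long as $\e<\theta(t,X(t))<4/s^2+2\nu$.
\begin{itemize}
\item When $\theta(t,X(t))$ reaches $\e$, $X$ jumps to the first point on its right where $\theta=2\e$. We call this a \emph{lower jump}.
\item When $\theta(t,X(t))$ reaches $4/s^2+2\nu$, $X$ jumps to the first point on its right where $\theta=4/s^2+\nu$. We call this an \emph{upper jump}.
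\end{itemize}
The \emph{free zone} is the set $\{x\ge X(t)\}$. We write $\xi=x-X(t)$ and $T(x)=\inf\{t:X(t)\ge x\}$.
\end{df}

The landing points exist because $\theta\to\theta_+$ as $x\to+\infty$. Since $v$ is uniformly continuous on bounded time intervals, the jumps do not accumulate. The function $T$ is continuous and nondecreasing.

\begin{lem}\label{lem:free}
In the free zone, $\e/2\le\theta\le C$ and $|y-y_+|\le Ce^{-\kappa\xi}$. In particular $p\le\gamma^{-4}$ there.
\end{lem}

We measure the distance to the fronts in the free zone by
\[
S=\int_X^\infty\Big[(e^{\kappa\xi}-1)\frac{n^2}4+\gamma e^{\kappa\xi}g^2\Big]dx,\qquad
D_+=\int_X^\infty e^{\kappa\xi}\big(n^2+n_x^2+\gamma g^2\big)dx .
\]

\begin{lem}\label{lem:S}
Between jumps,
\[
\frac{dS}{dt}\le\frac38\int_X^\infty\frac{n_x^2}v-cD_+-c_0\gamma\,g(t,X)^2 .
\]
At a jump over an interval $J$, $S$ decreases by at least $\gamma\int_Jg^2$.
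\end{lem}

We divide time into the \emph{windows} $I_j=[j\tau,(j+1)\tau)$, $j\ge0$.

\begin{lem}\label{lem:jumps}
For $t\in I_j$, the total length of the lower jumps that occur in $[j\tau,t]$ is at most
\[
C\tau+\frac C\tau\int_{(j-1)_+\tau}^tD_+ .
\]
\end{lem}

The constants in these three lemmas do not depend on $\nu$.

\section{Stability of the front}\label{sec:stab}

\subsection{Overall strategy}

Let $A(v)=\int_1^vs(v'-1)\,dv'/v'\ge0$. Our first functional and its dissipation are
\begin{align*}
\cG_1&=\int_{-\infty}^X\Phi\,dx+\int_X^\infty\frac{n^2}2\,dx+A(v(t,X))+S,\\
D_1&=\int_{-\infty}^X\frac{w_x^2}v\,dx+w(t,X)^2+\theta(t,X)+D_+ .
\end{align*}

\begin{prop}[Inequality for arbitrary states]\label{prop:large}
Between jumps, $d\cG_1/dt\le-cD_1$. At an upper jump $\cG_1$ does not increase. At a lower jump it increases by at most $5\e$ times the length of the jump.
\end{prop}

The loss at lower jumps cannot be avoided, since $D_1$ is of order $\e$ on the front itself. It is harmless in the windows where $D_1$ is larger, and we treat the other windows separately.

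\begin{df}
The window $I_j$ is \emph{calm} if $\int_{I_j}D_1\le\lambda\tau$. A \emph{block} is a union $[t_-,t_+)$ of consecutive calm windows. Its \emph{core} is $[t_-+3\tau,t_+)$.
\end{df}

\begin{lem}[Motion of the edge]\label{lem:geo}
If $t$, $t'$ and $T(x)$ belong to the core of a block, then
\[
|X(t)-X(t')-s(t-t')|\le C\lambda\Big(1+\frac{|t-t'|}\tau\Big),\qquad\theta(t,X(t))+\theta(T(x),x)\le C\lambda .
\]
\end{lem}

We now look behind $X$. Let $x\le X(t)$, with $T(x)$ and $t$ in the core of a block. We call $a=a(t,x)=t-T(x)$ the \emph{age} of $(t,x)$, and we define
\begin{gather*}
\Delta(t,x)=\{(t',x'):T(x)\le t'\le t,\ x\le x'\le X(t')\},\\
\cD(t,x)=\int_{T(x)-\tau}^tD_+\,dt'+\iint_{\Delta(t,x)}\frac{n_x^2}v .
\end{gather*}
The point $(t,x)$ is \emph{admissible} if
\begin{equation}\label{adm}
\cD(t,x)\le\gamma^{-1.9}e^{-a/\tau}.
\end{equation}
Both $\cD$ and $a$ are continuous, nondecreasing in $t$ and nonincreasing in $x$. Hence, if $(t,x)$ is admissible, so is every point of $\Delta(t,x)$.

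\begin{lem}[The transition zone]\label{lem:layer}
At an admissible point $(t,x)$ the following properties hold.
\begin{enumerate}
\item[(i)] We have $|\theta|\lesssim\lambda$ and $p\le2$. If $a\ge C\lambda$, then $|\theta|\lesssim1/\gamma$. If $a\ge\tau$, then $|q|\lesssim\gamma^{-1/6}e^{-a/(4\tau)}$.
\item[(ii)] $\displaystyle g(t,x)^2\lesssim\frac1\tau\int_{T(x)-\tau}^{T(x)}g(t',x)^2\,dt'+\gamma^2(a+\tau)\int_{T(x)-\tau}^tn_x(t',x)^2\,dt'$.
\end{enumerate}
Moreover, every point of age $a\le12\tau$ is admissible, and satisfies
\begin{equation}\label{short}
\cD(t,x)\lesssim\tau^2,\qquad\iint_{\Delta(t,x)}g^2\lesssim\gamma^{-1/3}\cD(t,x),\qquad\int_x^{X(t)}g(t,\cdot)^2\le\tau .
\end{equation}
\end{lem}

With this information we obtain an inequality whose error does not depend on the length of the block.

\begin{prop}[Inequality on a block]\label{prop:calm}
Let $[t_-,t_+)$ be a block of at least $30$ windows. There are times $t_1\le t_-+14\tau$ and $t_2\ge t_+-\tau$ in its core such that
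\[
\cG_1(t_2)+c\int_{t_1}^{t_2}D_+\le\cG_1(t_1)+o(\lambda\tau).
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:large}}\label{sec:large}

The difference between the fluxes of $\Phi$ and $n^2/2$ is
\begin{equation}\label{flux}
w\Big(\frac{w_x}v-q\Big)-n\sigma=-sw^2-s^2\theta w+s\theta q-s\theta\frac{w_x}v .
\end{equation}
Let $\cG(t,x_0)=\int_{-\infty}^{x_0}\Phi+\int_{x_0}^\infty n^2/2+A(v(t,x_0))$, so that $\cG_1=\cG(t,X)+S$. The time derivative of $A(v)$ cancels the last term of \eqref{flux}. Hence
\begin{align*}
\p_t\cG&=-\int_{-\infty}^{x_0}\frac{w_x^2}v-\int_{x_0}^\infty n_x\sigma+\big(-sw^2-s^2\theta w+s\theta q\big)(t,x_0),\\
\p_{x_0}\cG&=Q-s\theta w-\frac{s^2\theta^2}2+s\theta y_x=Q-\theta q-\frac{s^2\theta^2}2+\theta g .
\end{align*}
In the free zone, $Q\le\theta$ and $-q\le1$, so that
\begin{equation}\label{cost}
\p_{x_0}\cG-\gamma g^2\le2\theta-\frac{s^2\theta^2}2+\frac{\theta^2}{4\gamma}.
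\end{equation}
The right-hand side is negative if $\theta\ge4/s^2+\nu$ and $\gamma$ is large. It is at most $5\e$ if $\theta\le2\e$. Together with Lemma \ref{lem:S}, this proves the statements on jumps.

Between jumps we use $n_x\sigma\ge\frac34n_x^2/v-Cg^2$, Lemma \ref{lem:S}, \eqref{cost}, and the bound $q\le-1+\gamma^{-4}$ at $X$. Since $\dot X=s/4$, we find
\[
\frac{d\cG_1}{dt}\le-\int_{-\infty}^X\frac{w_x^2}v-cD_+
-\Big[s\Big(w+\frac{s\theta}2\Big)^2+\frac s2\,\theta\Big(1-\frac{s^2\theta}4\Big)-\frac{C\theta}\gamma\Big](t,X).
\]
If $\theta\le2/s^2$, the bracket is at least $c(w^2+\theta)$. If $2/s^2\le\theta\le4/s^2+2\nu$, we use in addition that $D_+\gtrsim n(t,X)^2=(w+s\theta)^2$. The two squares together control $w^2+\theta^2\ge c(w^2+1)$, while the other terms of the bracket are at least $-C(\nu+1/\gamma)$. It suffices to fix $\nu$ small enough. \qed

\subsection{Proof of Proposition \ref{prop:calm}}\label{sec:calm}

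Let $t_0=t_-+3\tau$. Since the windows are calm, we can choose $t_1\in(t_0+10\tau,t_0+11\tau)$ and $t_2\in(t_+-\tau,t_+)$ at which $D_1\le\lambda$ and $X$ does not jump.

\medskip
\noindent{\it First step: the gluing curve.}
For $t\in[t_1,t_2)$, let $z(t)$ be the largest $x\in[X(t_0),X(t)]$ such that $\cD(t,x)\ge\gamma^{-1.9}e^{-a(t,x)/\tau}$. If there is no such $x$, let $z(t)=X(t_0)$. We also set $z(t_2)=X(t_2-10\tau)$. By \eqref{short}, $z(t)\le X(t-10\tau)$. The function $z$ is nondecreasing and upper semicontinuous, and the points $(t,x)$ with $z(t)\le x\le X(t)$ are admissible. We define
\begin{equation}\label{defZ}
Z(t)=\max_{t\le t'\le t_2}\Big(z(t')-\frac{3s}2(t'-t)\Big),\qquad\ell(t)=X(t)-Z(t).
\end{equation}
Then $Z\ge z$, and $Z$ is Lipschitz with $0\le\dot Z\le3s/2$. If $t'$ realizes the maximum in \eqref{defZ}, then $Z(t')=z(t')$. In that case, with $a'=a(t',z(t'))\ge10\tau$, Lemma \ref{lem:geo} gives
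\begin{equation}\label{depth}
\ell(t)\ge\frac{9s}{10}\,a'+\frac{2s}5(t'-t)\ge9s\tau .
\end{equation}
At $t_1$ and $t_2$, the point $Z$ has age at most $11\tau$.

\medskip
\noindent{\it Second step: the differential inequality.}
Let $b(t,x)=\min(1,e^{-\alpha(x-Z(t))})$ and $e(t)=\alpha e^{-\alpha\ell(t)/2}$. We call \emph{tail} the interval $[Z,X-2s\tau]$. Its points have age at least $\tau$, so that $q=o(1)$ there. We set
\begin{align*}
\cG_2&=\int_\R\Big[b\,\Phi+(1-b)\Big(\frac{n^2}2+\frac{g^2}{2\gamma}\Big)\Big]dx+\frac1\gamma\int_Z^\infty b\,\eta^2\,dx+S,\\
D_2&=D_++\int_Z^X\frac{n_x^2}v+\int_\R b\,\frac{w_x^2}v+\int_Z^\infty b\,w^2+\int_{\rm tail}b\,(\theta^2+\eta^2).
\end{align*}
The functional $\cG_2$ does not increase at the jumps of $X$. We claim that between jumps
\begin{equation}\label{G2}
\frac{d\cG_2}{dt}\le-cD_2+Cr+Ce,\qquad r=\int_Z^Xg^2\Big(1-\frac pv\Big)^2dx .
\end{equation}
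By \eqref{ng}, \eqref{ent} and \eqref{flux}, the derivative of the first integral in $\cG_2$ is
\[
-\int b\,\frac{w_x^2}v-\int(1-b)\frac{n_x^2}v+\int(1-b)\,gn_x\Big(1-\frac pv\Big)+\alpha\int_Z^\infty b\,H,
\]
where
\[
H=-sw^2-s^2\theta w+s\theta q-s\theta\frac{w_x}v+\dot Z\Big(Q-s\theta w-\frac{s^2\theta^2}2-\frac{g^2}{2\gamma}\Big).
\]
The third integral is at most $\frac18\int(1-b)n_x^2/v+Cr+CD_+/\gamma$. Young's inequality gives
\[
\alpha H\le\frac{w_x^2}{2v}+\alpha\Big(-\frac s2w^2-s|\theta q|+\frac{3s}2Q+C\alpha\theta^2\Big).
\]
In the tail, $q=o(1)$ implies $Q\le\frac35|\theta q|$ and $|\theta q|\ge\gamma\theta^2/2$. As $\alpha\ll\gamma$, the expression in parentheses is then at most $-\frac s2w^2-c\gamma\theta^2$. To the right of the tail it is at most $-\frac s2w^2+C\alpha$, and there $\int b\le\alpha^{-1}e^{-\alpha\ell/2}$ by \eqref{depth}.

Next, by \eqref{ng},
\[
\frac d{dt}\,\frac1\gamma\int_Z^\infty b\,\eta^2\le\int_Z^\infty b\,\big[(o(1)-p)\eta^2+p\,w^2\big].
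\]
The term in $w^2$ is absorbed by $-\frac s2\alpha\int_Z^\infty bw^2$. The tail contributes $-\frac12\int_{\rm tail}b\eta^2$. To the right of the tail we use $\eta^2\lesssim1+g^2$ and \eqref{short}, which bound the contribution by $Ce+o(1)D_+$.

We add Lemma \ref{lem:S}, whose first term is absorbed because $b=o(1)$ on the free zone. It remains to recover $\int_Z^Xn_x^2/v$ without the weight $1-b$. The part of $[Z,\infty)$ where $b\ge1/2$ lies in the tail, and there $n_x=w_x+sv(w-\eta)$ gives $n_x^2\lesssim w_x^2+w^2+\eta^2$. This proves \eqref{G2}.

\medskip
\noindent{\it Third step: the error terms.}
We extend $D_2$ to $[t_0-\tau,t_1)$ by the integrand in time of $\cD(t_1,X(t_0))$, and we put $\mathcal I=\int_{t_0-\tau}^{t_2}D_2$. By \eqref{short},
\begin{equation}\label{II}
\mathcal I\le\int_{t_1}^{t_2}D_2+C\tau^2 .
\end{equation}
Since $Z$ is nondecreasing and $Z\ge X(t_0)$,
\begin{equation}\label{DD}
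\cD(t,x)\le\int_{T(x)-\tau}^tD_2\qquad\text{for }Z(t)\le x\le X(t).
\end{equation}

We first bound $r$. The points of age at most $\tau$ are covered by the sets $\Delta(\min(k\tau+2\tau,t_2),X(k\tau))$, $k\in\mathbb N$, and the corresponding time intervals have bounded overlap. By \eqref{short} and \eqref{DD}, these points contribute at most $C\gamma^{-1/3}\mathcal I$ to $\int r$. At points of age $a\ge\tau$, Lemma \ref{lem:layer}(i) gives $(1-p/v)^2\lesssim\gamma^{-1/3}e^{-a/(2\tau)}$. We multiply by Lemma \ref{lem:layer}(ii) and integrate, first in $t$ and then in $x$. These points contribute at most $C\gamma^{-1/3}(\gamma\tau)^2\mathcal I$. Therefore
\begin{equation}\label{rr}
\int_{t_1}^{t_2}r\lesssim\gamma^{-1/4}\mathcal I .
\end{equation}

To bound $e(t)$, let $t'$ realize the maximum in \eqref{defZ}. If $t'=t_2$ or $z(t')=X(t_0)$, then \eqref{depth} gives $\ell(t)\ge c\tau+c\min(t-t_0,t_2-t)$. Such times contribute at most $Ce^{-c\alpha\tau}$ to $\int e$. Otherwise, equality holds in \eqref{adm} at $(t',z(t'))$. Since $Z(t')=z(t')$, \eqref{DD} and \eqref{depth} yield
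\[
\gamma^{-1.9}e^{-C\ell(t)/\tau}\le\int_{|t''-t|\le C\ell(t)}D_2(t'')\,dt'' .
\]
As $\alpha\tau=\gamma^{0.01}$ is large, it follows that $e(t)\le\gamma^3e^{-c\alpha\tau}\int e^{-c\alpha|t-t''|}D_2(t'')\,dt''$. Hence
\begin{equation}\label{ee}
\int_{t_1}^{t_2}e\le\gamma^{-10}(\mathcal I+1).
\end{equation}
We have $\gamma^{-1/4}\tau^2=o(\lambda\tau)$. Gathering \eqref{G2}, \eqref{II}, \eqref{rr} and \eqref{ee}, we obtain
\begin{gather}
\cG_2(t_2)+c\int_{t_1}^{t_2}D_2\le\cG_2(t_1)+o(\lambda\tau),\label{G2int}\\
\sup_{[t_1,t_2]}\cG_2+\int_{t_1}^{t_2}(D_2+e)\lesssim\cG_2(t_1)+1 .\label{G2sup}
\end{gather}

\medskip
\noindent{\it Fourth step: comparison of the two functionals.}
At $t=t_1$ and $t=t_2$ we have $D_1\le\lambda$ and $\ell\lesssim\tau$. Hence $|w|\lesssim1$ on $[Z,X]$ and $A(v(t,X))\lesssim\lambda^2$. By Lemma \ref{lem:geo}, the points of age at most $C\lambda$ fill an interval of length $O(\lambda)$. Lemma \ref{lem:layer}(i) then gives
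\[
\int_Z^X\Big|\frac{n^2}2-\Phi\Big|=\int_Z^X\Big|s\theta w+\frac{s^2\theta^2}2-Q\Big|\lesssim\int_Z^X|\theta|\lesssim\lambda^2+\frac\tau\gamma .
\]
By \eqref{short}, $\gamma^{-1}\int_Z^\infty(g^2+b\eta^2)\lesssim\tau/\gamma$. Finally $\int_X^\infty b(\Phi+n^2)\lesssim e^{-9s\alpha\tau}$. Thus $|\cG_2-\cG_1|=o(\lambda\tau)$ at both times, and the proposition follows from \eqref{G2int}. \qed

\subsection{The global estimate and the proof of Theorem \ref{thm2}}

Fix $t_*>0$, and let $m$ be the number of windows contained in $[0,t_*]$ that are not calm. We apply Proposition \ref{prop:calm} to each maximal block in $[0,t_*]$ that has at least $30$ windows. There are at most $m+1$ such blocks. Let $\mathcal A$ be the complement in $[0,t_*]$ of the resulting intervals $[t_1,t_2]$. It contains the $m$ windows that are not calm, and it meets at most $C(m+1)$ windows. On $\mathcal A$ we use Proposition \ref{prop:large} and Lemma \ref{lem:jumps}. Summing, we get
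\[
\cG_1(t_*)+c\int_{\mathcal A}D_1+c\int_0^{t_*}D_+\le\cG_1(0)+C(m+1)\big(\e\tau+o(\lambda\tau)\big)+\frac{C\e}\tau\int_0^{t_*}D_+ .
\]
Now $\int_{\mathcal A}D_1\ge m\lambda\tau$, and $\e\ll\lambda\ll\tau$. So the error terms can be absorbed as soon as $\gamma$ exceeds a threshold that does not depend on the data, and
\begin{equation}\label{global}
\cG_1(t_*)+\int_{\mathcal A}D_1+\int_0^{t_*}D_++m\lambda\tau\le C(\cG_1(0)+1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $n=g=0$ on $[X_0,\infty)$ at time zero, so $\cG_1(0)\le E_0+C$. The bound on $\int_{-\infty}^X\Phi$ is contained in \eqref{global}. We have $\theta(t,X)\le D_1$ on $\mathcal A$, and $\theta(t,X)\le C\lambda$ outside $\mathcal A$ by Lemma \ref{lem:geo}. This bounds the last term.

For the remaining term, choose $Y$ such that $\bar v(X-Y)=\min\big(v(t,X),(1+v_+)/2\big)$. By \eqref{yy}, \eqref{Rprime} and Lemma \ref{lem:free}, the difference $f=y(t,\cdot)-\bar y(\cdot-Y)$ solves
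\[
f_x=-kf+n+g/s\quad\text{on }(X,\infty),\qquad s/2\le k\le C .
\]
Hence $\|f\|^2_{H^1(X,\infty)}\lesssim f(X)^2+D_+$. The value $f(X)$ vanishes unless $\theta(t,X)>\theta_+/2$, and then $t\in\mathcal A$ and $f(X)^2\lesssim D_1$. Since $u-\bar u(\cdot-Y)=n-s(v-\bar v(\cdot-Y))$, the result follows from \eqref{global} as $t_*\to\infty$.
\end{proof}

\subsection{Long-time behavior: proof of Theorem \ref{thm1}}\label{sec:long}

In this subsection $\gamma$ is fixed, and constants may depend on $\gamma$ and on the solution. By \eqref{global}, all the windows are calm after some time. We carry out the construction of Section \ref{sec:calm} on this infinite block, with $t_1$ fixed and $t_2\to\infty$. By Lemma \ref{lem:geo}, the quantity maximized in \eqref{defZ} tends to $-\infty$ as $t'\to\infty$. So on each bounded time interval, $Z$ does not depend on $t_2$ once $t_2$ is large. We thus obtain a curve $Z$ on $[t_1,\infty)$, and \eqref{G2sup} gives
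\begin{equation}\label{inf}
\sup_{t\ge t_1}\cG_2+\int_{t_1}^\infty(D_2+e)<\infty .
\end{equation}
Since $|\ell(t)-\ell(t')|\lesssim|t-t'|+\lambda$, the integrability of $e$ implies that $\ell(t)\to\infty$.

\medskip
\noindent{\it First step: compactness.}
By \eqref{ent},
\[
\frac d{dt}\int b\Big(\frac{\eta^2}2+Q\Big)+\int b\,\gamma p\,y_x^2=\alpha\int_Z^\infty b\Big(-qw+\dot Z\Big(\frac{\eta^2}2+Q\Big)\Big)\lesssim D_2+e .
\]
Thus $w$, $\eta$ and $y_x=w-\eta$ are bounded in $L^2(-\infty,Z(t))$. As $Q\gtrsim y^2$, $y$ is bounded in $H^1(-\infty,Z(t))$. With Lemmas \ref{lem:free} and \ref{lem:layer}, we conclude that $y$ is bounded on $[t_1,\infty)\times\R$, and that
\begin{equation}\label{yx}
\int_{t_1}^\infty\int_{-\infty}^{Z(t)}y_x^2<\infty .
\end{equation}
The equation $u_t=(u_x/v-p)_x$ is now uniformly parabolic, $p$ is bounded, and by \eqref{inf} $u$ is bounded in $L^2$ on unit intervals. So $u$ is bounded and uniformly H\"older continuous for $t\ge t_1+1$ \cite[Chapter III]{LSU}, and $y_t=u_x/v$ is bounded in $L^2$ on unit squares. The equation for $\eta$ in \eqref{ng} shows that $y_x(t,\cdot)$ is bounded in $L^2$ on unit intervals. Hence the space-time translates of $U$ are relatively compact for locally uniform convergence.

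\medskip
\noindent{\it Second step: identification of the limits.}
Let $t^j\to\infty$ and $x^j\in\R$. Up to a subsequence, $U(t^j+\cdot,x^j+\cdot)$ converges, and one of the following cases occurs.
\begin{itemize}
\item $x^j-X(t^j)\to+\infty$. The limit has $v=v_+$ by Lemma \ref{lem:free}, and $n=0$ by \eqref{inf}. It is $U_+$.
\item $x^j-X(t^j)\to-\infty$. To the right of $Z$, $y\to0$ by Lemma \ref{lem:layer}(i), because the age tends to infinity. To the left of $Z$, $y_x\to0$ by \eqref{yx}. So the limit $v$ does not depend on $x$. The bound on $\cG_2$ then forces $v=1$. Hence $u_x=v_t=0$, and the same bound forces $w=0$. The limit is $U_-$.
\item $x^j-X(t^j)$ is bounded. Since $\ell\to\infty$, \eqref{inf} shows that the limit satisfies $n_x=0$ everywhere, and $n=g=0$ for large $x$. So $n=0$, then $g_x=0$ by \eqref{ng}, and $g=0$. By \eqref{yy} the limit solves $y_x=-R/s$ and $y_t=R$. As $\e\le\theta(t,X(t))\le C\lambda<\theta_+$, it is a translate of $\bar U(x-st)$.
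\end{itemize}
For large $t$, define $Y(t)$ by $\bar v(X(t)-Y(t))=v(t,X(t))$. Then $X-Y$ is bounded, and in each of the three cases $U(t^j,x^j)-\bar U(x^j-Y(t^j))\to0$. This is the uniform convergence. The third case also gives $Y(t+h)-Y(t)\to sh$, uniformly for $h\in[0,1]$. Hence $Y(t)=st+o(t)$. \qed

\section{Proofs of some technical results}\label{sec:tech}

\subsection{The free zone: Lemmas \ref{lem:free}, \ref{lem:S} and \ref{lem:jumps}}

\begin{proof}[Proof of Lemma \ref{lem:free}]
Let
\[
\Pi(t,x)=\int_x^\infty(\eta(0,\cdot)-\eta_+)+\int_0^t(p(t',x)-p_+)\,dt',\qquad\Theta=y-y_+-\Pi .
\]
Then $\Pi_x=\eta_+-\eta$ and $\Theta_x=u-u_+$, so that
\[
\Theta_t-\frac{\Theta_{xx}}v=-(p-p_+).
\]
We argue on a bounded time interval $[0,t]$ on which $\theta\ge\e/2$ in the free zone. There $|p-p_+|\le\gamma^{-3}|y-y_+|$. Let $\varphi=e^{-\kappa\xi}$, and let $M<\infty$ be the supremum of $|y-y_+|/\varphi$ over this part of the free zone. Since $X(t)-c_0t$ is nondecreasing, \eqref{H} gives
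\[
|\Pi|\le(\gamma^{-2}+C\gamma^{-3}M)\varphi .
\]
The function $\varphi$ increases at jumps, and $\varphi_t-\varphi_{xx}/v\ge\kappa c_0\varphi/2$ between them. The parabolic boundary of the free zone consists of the initial half-line and of the points $(t,X(t))$, and there $\e\le\theta\le4/s^2+2\nu$. The maximum principle gives $|\Theta|\le C(1+\gamma^{-3}M)\varphi$, whence $M\le C$.

Now $\Theta+\gamma^{-2}\varphi$ is a supersolution and $\Theta-\gamma^{-2}\varphi$ a subsolution of $f_t=f_{xx}/v$. Since $|\Pi|\le2\gamma^{-2}$, we get $\e-C\gamma^{-2}\le\theta\le4/s^2+2\nu+C\gamma^{-2}$. This improves the bound $\theta\ge\e/2$, which therefore holds for all times.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:S}]
By \eqref{ng},
\[
\frac d{dt}\int_X^\infty(e^{\kappa\xi}-1)\frac{n^2}2=-\frac{\kappa c_0}2\int_X^\infty e^{\kappa\xi}n^2-\int_X^\infty(e^{\kappa\xi}-1)n_x\sigma-\kappa\int_X^\infty e^{\kappa\xi}n\sigma .
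\]
We have $n_x\sigma\ge\frac34n_x^2/v-Cg^2$. Since $\kappa\le c_0/8$ and $v\ge1$, we also have $\kappa|n\sigma|\le\frac14(\kappa c_0n^2+n_x^2/v+g^2)$. So the right-hand side is at most
\[
\frac34\int_X^\infty\frac{n_x^2}v-\int_X^\infty e^{\kappa\xi}\Big(\frac{\kappa c_0}4n^2+\frac{n_x^2}{2v}-Cg^2\Big).
\]
On the other hand, $|g_t|\le\gamma^{-3}|n_x|$ in the free zone, so that
\[
\frac d{dt}\int_X^\infty\gamma e^{\kappa\xi}g^2\le-c_0\gamma\,g(t,X)^2-\kappa c_0\gamma\int_X^\infty e^{\kappa\xi}g^2+\gamma^{-2}D_+ .
\]
We add half of the first estimate to the second. At a jump, the weights in $S$ decrease and the interval $J$ leaves the domain of integration.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:jumps}]
By \eqref{yy}, $|\theta_t|\lesssim1+|n|+|n_x|+|g|$ in the free zone. Let $x$ be swept by a lower jump during $[j\tau,t]$, so that $\theta(T(x),x)\le2\e$. The set of such $x$ for which
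\[
\int_{(j-1)_+\tau}^{T(x)}(n^2+n_x^2+g^2)(t',x)\,dt'\ge\tau
\]
has measure at most $\tau^{-1}\int_{(j-1)_+\tau}^tD_+$. For the other points, $\theta(t',x)\le C_1\tau$ for all $t'\in[(j-1)_+\tau,T(x)]$, with a constant $C_1$. If $j=0$ there are no such points, since $\theta(0,x)\ge\theta_+/2$.

If $j\ge1$, fix $t'\in I_{j-1}$ and let $F=\{x\ge X(t'):\theta(t',x)\le C_1\tau\}$. On $F$ we have $R\le-1/2$, so \eqref{yy} gives $\theta_x\ge c-C(n^2+g^2)$. Moreover $\int_F\theta_x=\int_X^\infty\p_x\min(\theta,C_1\tau)\le C_1\tau$. Hence $|F|\lesssim\tau+D_+(t')$, and we average over $t'\in I_{j-1}$.
\end{proof}

\subsection{Motion of the edge: Lemma \ref{lem:geo}}

The dissipation gives no pointwise control of $\sigma$, but it does control the time integrals of $\sigma$ along a particle path.

\begin{lem}\label{lem:osc}
Let $J$ be a time interval of length $L\ge\tau$, let $x\in\R$, and set $\Lambda^2=\int_J\int_x^{x+\sqrt\tau}(n^2+n_x^2+\sigma^2)$. Then
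\[
\sup_{t',t''\in J}\Big|\int_{t'}^{t''}\sigma(t,x)\,dt\Big|+\int_J|n(t,x)|\,dt\lesssim(L/\tau)^{1/2}\tau^{1/4}\Lambda .
\]
\end{lem}

\begin{proof}
By \eqref{ng} there is a function $N$ with $N_x=n$ and $N_t=\sigma$. On the unit square, the embedding $W^{2,1}_2\subset C^0$ \cite[Chapter II, Lemma 3.3]{LSU} and the Poincar\'e inequality bound the uniform distance from $N$ to the affine functions of $x$ by $C(\|N_t\|_{L^2}+\|N_{xx}\|_{L^2})$. By parabolic scaling, this bounds the first term when $L=\tau$. For the second term, we use $n(t,x)^2\lesssim\tau^{-1/2}\int_x^{x+\sqrt\tau}(n^2+n_x^2)$. In general, we cover $J$ by at most $2L/\tau$ subintervals of length $\tau$ with bounded overlap, and we apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geo}]
In any window of the block other than the first, choose a time $t_0$ with $D_1(t_0)\le\lambda$, and let $x_0=X(t_0)$. At this time $\theta(t_0,x_0)\le\lambda$. In the free zone, $|n|\lesssim\sqrt\lambda$, $\int g^2\le\lambda/\gamma$ and $R=-1+O(\theta+\gamma^{-4})$. The first equation in \eqref{yy} thus gives
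\[
y(t_0,x)=\frac{x-x_0}s+O(\lambda)\qquad\text{for }x_0\le x\le x_0+4s\tau .
\]
Let $x$ be in this range, and let $t$ be in the block, with $t_0\le t\le\min(t_0+3\tau,T(x))$. The set $[t_0-\tau,t)\times[x,\infty)$ lies in the free zone. So Lemma \ref{lem:osc} applies with $\Lambda^2\lesssim\lambda\tau$, and its right-hand side is $O(\tau^{3/4}\lambda^{1/2})=o(\lambda)$. The second equation in \eqref{yy} now gives
\begin{equation}\label{aff}
y(t,x)=\frac{x-x_0}s-(t-t_0)+O(\lambda).
\end{equation}
Let $\psi(t)=X(t)-x_0-s(t-t_0)$. Since $y\ge0$ in the free zone, \eqref{aff} implies $\psi\ge-C\lambda$. Between jumps, $\psi$ decreases. As long as $\psi\le C\lambda$, \eqref{aff} gives $\theta(t,X)\lesssim\lambda$, so only lower jumps occur. They pass only over points where $\theta\le2\e$, and so by \eqref{aff} they end with $\psi\le C\lambda$. Thus $|\psi|\lesssim\lambda$ on the part of $[t_0,t_0+3\tau]$ that lies in the block, and the bounds on $\theta$ follow. Any two times of the core at distance at most $\tau$ lie in such an interval. The general estimate on $X$ follows by summation.
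\end{proof}

\subsection{The transition zone: Lemma \ref{lem:layer}}

Let $(t,x)$ be admissible, and write $\Delta=\Delta(t,x)$, $\cD=\cD(t,x)$ and $L=a+\tau$. Particles enter $\Delta$ with $p\le\gamma^{-4}$ and $\theta\lesssim\lambda$. By a continuity argument in $t$, we may assume that $p\le2$ and $\theta\le\tau$ in $\Delta$, provided that we improve these two bounds.

\medskip
\noindent{\it First step: integral bounds.}
We have $|g_t|\lesssim\gamma|n_x|$ in $\Delta$ and in the free zone. Integrating from a time in $[T(x)-\tau,T(x)]$, and averaging over that time, we get (ii). The same estimate holds at all points of $\Delta$, and it yields $\iint_\Delta g^2\lesssim(\gamma L)^2\cD$. By Lemma \ref{lem:geo}, $X(t)-x\lesssim L$. Hence $n(t',x')^2\lesssim D_+(t')+L\int_x^{X(t')}n_x^2$ in $\Delta$, and
\begin{equation}\label{nn}
\iint_\Delta n^2\lesssim(L+L^2)\cD .
\end{equation}
So for every $x'\in[x,X(t)]$, Lemma \ref{lem:osc} applies on $J=[T(x)-\tau,t]$ with $\Lambda^2\lesssim(\gamma L)^2\cD$. Its left-hand side, multiplied by $1+s$, is at most a number $\delta$ such that
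\begin{equation}\label{delta}
\gamma\delta\lesssim\gamma^{0.775}(L/\tau)^{3/2}\sqrt{\cD}\lesssim\gamma^{-1/6}e^{-a/(4\tau)} .
\end{equation}

\medskip
\noindent{\it Second step: pointwise bounds.}
Fix $x'\in[x,X(t)]$. By \eqref{yy}, $y_t=R+\Xi_t$ along this particle, where $\Xi$ vanishes at $T(x')$ and has oscillation at most $\delta$. Since $R>0$ when $y<0$, we get $y\ge-\delta$. Thus $p\le1+o(1)$.

For $0\le\theta\le\tau$ we have $R\le-\frac12\min(1,\gamma y)$. The function $\tilde y=y-\Xi$ therefore satisfies
\[
\tilde y_t\le-\tfrac12\min\big(1,\gamma(\tilde y-\delta)\big)\qquad\text{whenever }\tilde y>\delta,
\]
and its initial value is $O(\lambda)$ by Lemma \ref{lem:geo}. Hence $y\lesssim\lambda$, which closes the continuity argument. Moreover, at any age $a'\ge C\lambda$,
\[
-\delta\le y\le2\delta+\gamma^{-1}e^{-\gamma(a'-C\lambda)/2}.
\]
With $x'=x$ and \eqref{delta}, this proves (i).

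\medskip
\noindent{\it Third step: a better bound on $g$ when $a\le12\tau$.}
Fix $x'$ as before and a time $t^0\in[T(x')-\tau,T(x')]$. Along the particle $x'$, set
\[
P=\int_{t^0}^{\,\cdot}p,\qquad N=\int_{t^0}^{\,\cdot}\sigma,\qquad E=p(t^0)\exp\Big(\gamma\int_{t^0}^{\,\cdot}(1+sw)\Big).
\]
Since $p=e^{-\gamma y}$ and $y_t=\sigma+p-1-sw$, we have $pe^{\gamma P}=Ee^{-\gamma N}$. By \eqref{ng},
\[
\p_t\big(ge^{\gamma P}\big)=-\gamma pe^{\gamma P}\sigma=E\,\p_t\big(e^{-\gamma N}-1\big).
\]
We integrate by parts in time. We have $|e^{-\gamma N}-1|\lesssim\gamma\delta$ and $|E_t|\lesssim\gamma(1+|n|)E$. Also $e^{-\gamma P(t')}E(t'')\lesssim1$ for $t''\le t'$. Therefore
\[
|g(t',x')|\lesssim|g(t^0,x')|+\gamma\tau\cdot\gamma\delta\lesssim|g(t^0,x')|+\gamma^{0.795}\sqrt{\cD}.
\]
We square, average over $t^0$, and integrate in $x'$. For $T(x)\le t'\le t$ this gives
\begin{equation}\label{gg}
\int_x^{X(t')}g(t',\cdot)^2\lesssim\big((\gamma\tau)^{-1}+\tau\gamma^{1.59}\big)\cD\lesssim\gamma^{0.61}\cD .
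\end{equation}
Integrating in $t'$, we obtain $\iint_\Delta g^2\lesssim\gamma^{-0.37}\cD$.

\medskip
\noindent{\it Fourth step: points of age $a\le12\tau$ are admissible.}
Fix $x$ and let $t$ increase from $T(x)$. Initially $\cD\lesssim\lambda\tau$. As long as $(t,x)$ is admissible, the identity $n_x=w_x+sv\big(n+(g-R)/s\big)$ gives $n_x^2\lesssim w_x^2+n^2+g^2+1$ in $\Delta$. The windows are calm and $|\Delta|\lesssim\tau^2$. So, by \eqref{nn} and the third step,
\[
\cD\le C\lambda\tau+C\tau^2+o(1)\cD .
\]
Hence $\cD\lesssim\tau^2=\gamma^{-1.96}$, and \eqref{adm} holds strictly. By continuity, $(t,x)$ remains admissible up to age $12\tau$. Finally, \eqref{gg} gives the last bound in \eqref{short}. \qed

\end{document}
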